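\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[shortlabels]{enumitem}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{assumptionA}{Assumption A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
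\DeclareMathOperator{\vol}{vol}

\title[Weak solutions to the special holonomy equations]{Analyticity of weak solutions to the special holonomy equations at critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a continuous $G_2$, $\mathrm{Spin}(7)$, Calabi--Yau or hyperk\"ahler structure whose defining forms are closed as distributions is real analytic and parallel after a bi-Lipschitz change of coordinates. It suffices that the forms are measurable and that their metric is uniformly elliptic with small mean oscillation. The coordinate change need not be $C^1$, and the smallness cannot be dropped.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $n\ge2$ and let $\sigma_0=(\alpha_1,\dots,\alpha_\ell)$ be a family of constant forms on $\R^n$, of degrees between $1$ and $n-1$. On an oriented $n$-manifold $M$ we study the first-order system
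\begin{equation}\label{eq:SH}\tag{SH}
 d\sigma=0,\qquad \sigma=e^*\sigma_0 .
\end{equation}
The coframe $e$ assigns to each $x\in M$ an orientation preserving isomorphism $e(x)\colon T_xM\to\R^n$, and it induces the metric $g=e^\top e$. For a matrix $A$, put $A\cdot\sigma_0=\frac{d}{dt}\big|_{t=0}(I+tA)^*\sigma_0$. Throughout, the model $\sigma_0$ is subject to three algebraic conditions, compare Bryant~\cite[\S0.5]{Bryant}.

\begin{assumptionA}\leavevmode
\begin{enumerate}[\normalfont(1)]
\item (Orthogonal stabilizer) The group $G=\{\gamma\in\mathrm{GL}_n(\R):\gamma^*\sigma_0=\sigma_0\}$ is contained in $\SO(n)$. Its Lie algebra is denoted by $\fg$.
\item (Duality) The span of $\alpha_1,\dots,\alpha_\ell$ is invariant under the Hodge star.
\item (Detection of torsion) If $W_1,\dots,W_n$ are skew-symmetric matrices with $\sum_i dx^i\wedge(W_i\cdot\sigma_0)=0$, then $W_i\in\fg$ for all $i$.
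\end{enumerate}
\end{assumptionA}

For smooth $e$, condition (3) says precisely that the Levi-Civita derivative $\nabla\sigma$ vanishes at every point where $d\sigma$ does. Smooth solutions to~\eqref{eq:SH} therefore have holonomy contained in $G$.

\begin{example}[Special holonomy groups]\label{ex:groups}
Assumption~A holds for the following standard models, see~\cite{Salamon}.
\[
\begin{array}{lll}
G & n & \sigma_0\\ \hline
G_2 & 7 & \varphi_0,\ {*\varphi_0}\\
\mathrm{Spin}(7) & 8 & \text{the Cayley form}\\
\SU(m),\ m\ge2 & 2m & \omega,\ \omega^{m-1},\ \operatorname{Re}\Omega,\ \operatorname{Im}\Omega\\
\Sp(m),\ m\ge1 & 4m & \omega_i,\ \omega_i^{2m-1}\quad(i=1,2,3)\\
\Sp(m)\Sp(1),\ m\ge3 & 4m & \Theta=\omega_1^2+\omega_2^2+\omega_3^2,\ \Theta^{m-1}
\end{array}
\]
Condition (3) is due to Fern\'andez and Gray~\cite{FG} in the first line, to Fern\'andez~\cite{Fernandez} in the second, and to Swann~\cite{Swann} in the last. For $\SU(m)$ it is the usual pointwise argument. Where $d\Omega=0$ the Nijenhuis tensor vanishes, so that $d\omega=0$ gives $\nabla\omega=0$. Then $\nabla\Omega=i\vartheta\otimes\Omega$ for a real covector $\vartheta$, and $\vartheta\wedge\Omega=0$ forces $\vartheta=0$. For $\Sp(m)$, apply this to $\omega_1$ and $(\omega_2+i\omega_3)^m$ and permute the indices. The powers in the table add no equations to~\eqref{eq:SH}, since products of bounded closed forms are closed.
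\end{example}

System~\eqref{eq:SH} is meaningful for forms without any derivatives, and the supremum norm is invariant under its scaling. We ask whether solutions at this level of regularity are anything other than smooth solutions written in bad coordinates. For $\Lambda\ge1$, let $K_\Lambda$ be the compact set of matrices $E$ with $\det E>0$ such that $E$ and $E^{-1}$ have operator norm at most $\Lambda$.

\begin{definition}[Bounded $G$-structures and weak solutions]
A \emph{bounded $G$-structure with constant $\Lambda$} on an open set $U\subseteq\R^n$ is a family $\sigma=e^*\sigma_0$ with $e\colon U\to K_\Lambda$ measurable. Its \emph{metric} is $g=e^\top e$ and its \emph{torsion} is the distribution $T=d\sigma$. It is a \emph{bounded weak solution} to~\eqref{eq:SH} if $T=0$. A map $u\in W^{1,2}(U;\R^n)$ is \emph{harmonic} if
\[
 \Div(Du\,a)=0,\qquad a=\sqrt{\det g}\;g^{-1}.
\]
On $M$, these notions are understood locally in oriented charts.
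\end{definition}

The family $\sigma$ determines $e$ up to left multiplication by a measurable $G$-valued map, and so it determines $g$. Our answer to the question needs a hypothesis on $g$ only.

\begin{theorem}[Analyticity of weak solutions to~\eqref{eq:SH}]\label{thm:main}
Let $\sigma_0$ satisfy Assumption~A, and let $\sigma$ be a bounded weak solution to~\eqref{eq:SH} on $M$. Suppose that its metric $g$ is continuous or, more generally, locally of vanishing mean oscillation.
\begin{itemize}
\item (Charts) $M$ is covered by harmonic charts that are bi-Lipschitz with respect to the given smooth structure and form a real analytic atlas.
\item (Regularity) In these charts $\sigma$ and $g$ are real analytic and $\nabla\sigma=0$. In particular, the holonomy of $g$ is contained in $G$.
\item (Smooth structure) If $M$ is closed and $g$ is continuous, then $M$ with the new atlas is diffeomorphic to $M$ with the old one.
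\end{itemize}
\end{theorem}

The classical route to analyticity passes through curvature. Sufficiently differentiable solutions for the groups in Example~\ref{ex:groups} are Einstein, and Einstein metrics are analytic in harmonic coordinates by the theorem of DeTurck and Kazdan~\cite{DK}. Neither step is available here. The Ricci tensor of a continuous metric is not defined as a distribution. Harmonic coordinates exist for H\"older and Dini continuous metrics~\cite{Taylor,JLS}, but harmonic functions for merely continuous coefficients need not even be Lipschitz~\cite{JMV}. The charts must therefore be extracted from the equation itself.

The closest results known to us each assume more. Street and Yao~\cite{SY} regularize a coframe by a change of coordinates when its exterior derivative is regular. This corresponds to the trivial group, and they start from a positive H\"older exponent. Martino and Rivi\`ere~\cite{MR} construct harmonic coordinates for weak immersions, where the second fundamental form is controlled. For $G_2$, Li and Li~\cite{LL} recently lowered the closeness assumption in the stability theorem of Lotay and Wei~\cite{LW} for the Laplacian flow to the $C^0$-norm. That result presupposes a nearby smooth torsion-free structure. To our knowledge, the regularity of continuous solutions was open for every group in Example~\ref{ex:groups}.

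Theorem~\ref{thm:main} comes from a scale-invariant local statement, which allows for torsion. For a ball $B$ of radius $r$ and $q\in(n,\infty)$, write
\[
 [g]_B=\sup_{B'\subseteq B}\fint_{B'}|g-g_{B'}|,\qquad
 \tau(B)=r\Big(\fint_B|T|^q\Big)^{1/q},
\]
where the supremum runs over balls and $g_{B'}$ is the mean of $g$ on $B'$.

\begin{theorem}[Torsion controls the structure]\label{thm:local}
Let $\sigma_0$ satisfy Assumption~A, $q\in(n,\infty)$ and $\Lambda\ge1$. There are $\eps,C>0$ with the following property. If $\sigma$ is a bounded $G$-structure with constant $\Lambda$ on a ball $B$ of radius $r$, with $T\in L^q(B)$ and
\[
 [g]_B+\tau(B)\le\eps,
\]
then there is a harmonic $2\Lambda$-bi-Lipschitz map $u$ from $\frac1{16}B$ onto an open set $V\subseteq\R^n$ such that $\tilde\sigma=(u^{-1})^*\sigma$ belongs to $W^{1,q}(V)$ and
\[
 r\Big(\fint_V|D\tilde\sigma|^q\Big)^{1/q}\le C .
\]
If $T=e^*T_0$ for a constant $G$-invariant family of forms $T_0$, for instance if $T=0$, then $\tilde\sigma$ and its metric are real analytic.
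\end{theorem}

The last assertion also covers weak nearly parallel $G_2$-structures and weak nearly K\"ahler $\SU(3)$-structures.

The proof is organized around the \emph{defect} $\dist(Du\,e^{-1},G)$ of a harmonic map $u$. We show that a small $L^q$-average of the defect bounds its supremum, and we do so before knowing that $u$ is invertible. After freezing the coframe, $Du\,e^{-1}-I$ solves an overdetermined elliptic system with a quadratic error. Smallness in $L^q$ does not suffice to absorb this error. We close the gap with a reverse H\"older inequality, which uses the small oscillation of $g$ at all scales.

Several of the tools are borrowed. Subtracting the Piola identity from the Laplace equation is a device from the rigidity theory of Reshetnyak~\cite{Reshetnyak} and Friesecke, James and M\"uller~\cite{FJM1}. Correcting a harmonic map linearly at each scale is familiar from Avellaneda and Lin~\cite{AL} and Cheeger and Naber~\cite{CN}. Gradient estimates through the sharp maximal function go back to Iwaniec~\cite{Iwaniec}, and small mean oscillation was used to control the nonlinear terms of elliptic systems by Moser~\cite{Moser}.

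We record three consequences. The first is the analogue of Hilbert's nineteenth problem for Hitchin's volume functional~\cite{Hitchin}.

\begin{corollary}[Critical points, limits and singular sets]\label{cor:applications}
Let $\sigma_0$ satisfy Assumption~A.
\begin{enumerate}[\normalfont(a)]
\item Let $\varphi$ be a continuous, weakly closed, positive $3$-form on a closed $7$-manifold. If the volume is stationary at $\varphi$ under all variations $\varphi+t\,d\chi$ with $\chi$ a smooth $2$-form, then $\varphi$ is the bi-Lipschitz pull-back of an analytic torsion-free $G_2$-structure.
\item Let $\sigma_k$ be bounded $G$-structures on $M$ with $d\sigma_k\to0$ in $W^{-1,2}_\loc$. If their metrics converge locally uniformly to a continuous Riemannian metric $g$, then $g$ is analytic in bi-Lipschitz harmonic charts and has holonomy contained in $G$.
\item Let $\Sigma\subseteq M$ be closed with $\mathcal H^{n-1}(\Sigma)=0$, and let $\sigma$ be a smooth solution to~\eqref{eq:SH} on $M\setminus\Sigma$. If its metric extends to a continuous Riemannian metric on $M$, then $\sigma$ extends analytically across $\Sigma$ in bi-Lipschitz harmonic charts.
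\end{enumerate}
\end{corollary}

\begin{remark}[The charts need not be $C^1$]
We adapt a spiral in the style of Calabi and Hartman~\cite{CH}. Take $0\ne W\in\fg$, $h(x)=\log\log(1/|x|)$ and $u(x)=\exp(h(x)W)x$ near the origin. Then $u$ is bi-Lipschitz, and $u^*\sigma_0=(I+Wx\otimes\nabla h)^*\sigma_0$ is a continuous weak solution. A bi-Lipschitz chart in which it is smooth differs from $u$ by an isometry between smooth metrics, hence by a diffeomorphism. Like $u$, such a chart is not differentiable at the origin.
\end{remark}

\begin{remark}[Smallness is needed]
The winding map $u(\rho\mathrm e^{i\vartheta},y)=(\rho\mathrm e^{2i\vartheta},y)$ of $\mathbb C\times\R^{n-2}$ has $Du\in K_2$. Thus $u^*\sigma_0$ is a bounded weak solution, whose metric has cone angle $4\pi$ along the axis. Isolated singularities occur as well. The cone over the inhomogeneous nearly K\"ahler $6$-sphere of Foscolo and Haskins~\cite{FH} is a bounded weak $G_2$-solution on $\R^7$ with curvature unbounded near the origin.
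\end{remark}

\subsection*{Open problems}
Two borderline cases are not reached by our argument.
\begin{itemize}
\item (Critical torsion) Does a version of Theorem~\ref{thm:local} hold for the groups of Example~\ref{ex:groups} when $T$ is small in $L^n$?
\item (Degenerate metrics) What remains of Theorem~\ref{thm:main} if only the conformal class of $g$ is continuous, and the conformal factor may vanish or blow up?
\end{itemize}

\subsection*{Notation}
From now on $\sigma_0$, $\Lambda$ and $q\in(n,\infty)$ are fixed, and $\beta=1-n/q\in(0,1)$. Constants implicit in $\lesssim$ and $\approx$, as well as unspecified smallness thresholds, depend only on these data. The concentric dilate of a ball $B$ is $\lambda B$, and $\|f\|_{s,B}=(\fint_B|f|^s)^{1/s}$. Matrices carry the Frobenius norm, and $\fm$ is the orthogonal complement of $\fg$ in $\R^{n\times n}$. We write $(v\otimes\xi)_{ij}=v_i\xi_j$ and identify vectors with covectors. The divergence of a matrix field is taken row by row. The cofactor matrix of an invertible $E$ is $\cof E=(\det E)E^{-\top}$.

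\section{Preliminaries on constant coefficient operators}\label{sec:linear}

Put $S(A)=A+A^\top-(\tr A)I$. For $E\in K_\Lambda$, consider on $\fm$-valued maps the operator
\begin{equation}\label{eq:P}
 P_EA=\Big(d\big(E^*(A\cdot\sigma_0)\big),\ \Div\big(S(A)\cof E\big)\Big).
\end{equation}
Its components linearize~\eqref{eq:SH} and the harmonic gauge. For an operator $P=\sum_iP^i\partial_i$ we write $P(\xi)=\sum_i\xi_iP^i$.

\begin{proposition}[Ellipticity]\label{prop:elliptic}
For $E\in K_\Lambda$, $\xi\in\R^n$ and $A\in\fm$ we have $|P_E(\xi)A|\approx|\xi||A|$.
\end{proposition}

\begin{proof}
By compactness, it is enough to prove that $P_E(\xi)$ is injective for $\xi\ne0$. Since
\[
 P_E(E^\top\xi)A=\big(E^*(\xi\wedge(A\cdot\sigma_0)),\ (\det E)\,S(A)\xi\big),
\]
we must show that $|\xi|=1$, $\xi\wedge(A\cdot\sigma_0)=0$ and $S(A)\xi=0$ imply $A\in\fg$.

\textbf{Step 1}: $\fg$ contains no non-zero matrix $\xi\otimes v-v\otimes\xi$. Otherwise $G$ contains all rotations of some plane $\Pi$ that fix $\Pi^\perp$ pointwise. The rotation by $\pi$ acts as $-1$ on $\Lambda^1\Pi\otimes\Lambda^*\Pi^\perp$. Hence every $\alpha_j$ lies in $(\Lambda^0\Pi\oplus\Lambda^2\Pi)\otimes\Lambda^*\Pi^\perp$ and is fixed by $\mathrm{SL}(\Pi)$. This contradicts Assumption~A(1).

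\textbf{Step 2}: the kernel of the symbol. Split $A=H+W$ with $H$ symmetric and $W$ skew, and define skew matrices $W_i$ by
\[
 (W_i)_{jk}=\xi_iW_{jk}+\xi_jH_{ki}-H_{ji}\xi_k .
\]
The difference $\xi_iA_{jk}-(W_i)_{jk}$ is symmetric in $i$ and $k$. Because $A\cdot\alpha=\sum_{j,k}A_{jk}\,dx^k\wedge(\partial_j\lrcorner\,\alpha)$ for every matrix $A$ and form $\alpha$, it follows that
\[
 \sum_i dx^i\wedge(W_i\cdot\sigma_0)=\xi\wedge(A\cdot\sigma_0)=0 .
\]
Assumption~A(3) now gives
\begin{equation}\label{eq:in_g}
 (\xi\cdot z)W+\xi\otimes Hz-Hz\otimes\xi\in\fg,\qquad z\in\R^n .
\end{equation}
For $z\perp\xi$, Step~1 shows that $Hz\in\R\xi$. Thus $H=\frac12(v\otimes\xi+\xi\otimes v)$ for some $v$, and~\eqref{eq:in_g} with $z=\xi$ reads $A-v\otimes\xi\in\fg$. As $S$ vanishes on skew matrices, $0=S(A)\xi=S(v\otimes\xi)\xi=v$. So $A\in\fg$.
\end{proof}

The next estimates are standard for operators with injective symbol. Their constants depend on $p$, the dimensions, and the two bounds for the symbol.

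\begin{lemma}[Linear estimates]\label{lem:linear}
Let $P=\sum_iP^i\partial_i$ have constant coefficients with $|P(\xi)v|\approx|\xi||v|$, and let $p\in(1,\infty)$.
\begin{enumerate}[\normalfont(a)]
\item For $v\in L^p(\R^n)$ we have $\|v\|_{L^p}\lesssim\|Pv\|_{W^{-1,p}}+\|v\|_{W^{-1,p}}$.
\item Let $B$ be a ball of radius $r$, and let $v,f^i,t\in L^p(B)$ satisfy $Pv=\sum_i\partial_if^i+t$ in $B$. Put $Y=\|f\|_{p,B}+r\|t\|_{p,B}$. There is a constant $v_0$ with $|v_0|\lesssim\|v\|_{p,B}+Y$ and
\[
 \|v-v_0\|_{p,\theta B}\lesssim\theta\|v\|_{p,B}+\theta^{-n}Y,\qquad\theta\in(0,\tfrac12].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q(\xi)=P(\xi)^\top P(\xi)$. Part~(a) is Mikhlin's theorem applied to the identity $\hat v=(1+Q(\xi))^{-1}\big(\hat v-iP(\xi)^\top\widehat{Pv}\big)$.

In~(b) we may take $r=1$. Integration in $x_1$ writes $t=\partial_1t'$ with $\|t'\|_{p,B}\lesssim\|t\|_{p,B}$, so we may also take $t=0$. Extend $f$ by zero and define $z$ by $\hat z=Q(\xi)^{-1}P(\xi)^\top\sum_i\xi_i\hat f^i$. Mikhlin's theorem gives $\|z\|_{p,B}\lesssim Y$. The function $h=v-z$ solves the constant coefficient elliptic system $P^*Ph=0$ in $B$, whence $\|h\|_{C^1(\frac12B)}\lesssim\|v\|_{p,B}+Y$. Take $v_0=h(0)$.
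\end{proof}

\section{A priori properties of bounded \texorpdfstring{$G$}{G}-structures}\label{sec:apriori}

We first show that convergence of the metrics forces convergence of the forms.

\begin{lemma}[Compactness]\label{lem:compact}
Let $\sigma_k=e_k^*\sigma_0$ be bounded $G$-structures with constant $\Lambda$ on a ball. Suppose that $g_k\to g$ almost everywhere and $d\sigma_k\to0$ in $W^{-1,2}_\loc$. Then there is a bounded weak solution $\sigma=e^*\sigma_0$ with constant $\Lambda$ and metric $g$ such that, along a subsequence, $\dist(e_ke^{-1},G)\to0$ almost everywhere.
\end{lemma}

\begin{proof}
Pass to a subsequence with $\sigma_k\rightharpoonup\sigma$ in $L^2$. For a member $\alpha$ of $\sigma_0$, let $\phi$ be the weak limit of $\phi_k=e_k^*\alpha$. The forms $*_{g_k}\phi_k=e_k^*(*\alpha)$ converge weakly to $*_g\phi$. By Assumption~A(2), their exterior derivatives tend to zero in $W^{-1,2}_\loc$, as do those of $\phi_k$. The div--curl lemma for forms~\cite{RRT} then allows us to pass to the limit in the product:
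\[
 |\alpha|^2\vol_{g_k}=\phi_k\wedge*_{g_k}\phi_k\longrightarrow\phi\wedge*_g\phi=|\phi|_g^2\vol_g
\]
as distributions. Hence $|\phi|_g=|\alpha|=\lim_k|\phi_k|_g$ almost everywhere, and so $\phi_k\to\phi$ strongly in $L^2$.

Along a further subsequence, $\sigma_k\to\sigma$ almost everywhere. For almost every $x$, each accumulation point $E\in K_\Lambda$ of $e_k(x)$ then satisfies $E^*\sigma_0=\sigma(x)$ and $E^\top E=g(x)$. Any two of them differ by left multiplication with an element of $G$. A measurable choice $e(x)$ of accumulation point has the required properties.
\end{proof}

For the remainder of the paper, unless stated otherwise, $\sigma=e^*\sigma_0$ is a bounded $G$-structure with constant $\Lambda$ on an open subset of $\R^n$, with $T\in L^q$.

\begin{definition}[Flat balls and defect]
For $\eps\in(0,1)$, a ball $B$ in the domain of $\sigma$ is \emph{$\eps$-flat} if $[g]_B+\tau(B)\le\eps$. The \emph{defect} of $u\in W^{1,2}(B;\R^n)$ is the function
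\[
 w_u=\dist(Du\,e^{-1},G).
\]
\end{definition}

The defect does not depend on the choice of $e$. Both notions are preserved when $e(x)$ and $u(x)$ are replaced by $e(x_0+rx)$ and $r^{-1}u(x_0+rx)$. For balls $B'\subseteq B$ of radii $r'$ and $r$ we have
\begin{equation}\label{eq:tau}
 \tau(B')\le(r'/r)^\beta\,\tau(B),
\end{equation}
so balls inside an $\eps$-flat ball are $\eps$-flat.

Select measurably a point $\gamma(x)\in G$ nearest to $Du\,e^{-1}(x)$, and replace $e$ by $\gamma e$. The identity is then a nearest point, and minimality gives
\begin{equation}\label{eq:adapted}
 Du=(I+A)e,\qquad A\in\fm,\qquad|A|=w_u .
\end{equation}
We call this coframe \emph{adapted to $u$}. In particular, $1+|Du|\approx1+w_u$. If we instead choose the coframe for which $|eE^{-1}-I|$ is least, we obtain for every matrix $F$ and every $E\in K_\Lambda$ that
\begin{equation}\label{eq:compare}
 \big|w_u-\dist(FE^{-1},G)\big|\lesssim|Du-F|+|F|\dist(eE^{-1},G).
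\end{equation}

\begin{proposition}[Estimates on flat balls]\label{prop:apriori}
There is a function $\mu$ with $\mu(\eps)\to0$ as $\eps\to0$, depending only on $\sigma_0,\Lambda,q$, such that the following is true for small $\eps$. Let $B$ be $\eps$-flat and $u\in W^{1,2}(B;\R^n)$.
\begin{enumerate}[\normalfont(a)]
\item There is $E\in K_\Lambda$ with $\|\dist(eE^{-1},G)\|_{q,B}\le\mu(\eps)$.
\item There is $E\in K_\Lambda$ with $\|Du-E\|_{2,B}\lesssim\|w_u\|_{2,B}+\eps^{1/2}$.
\item If $u$ is harmonic, then $Du\in L^{6nq}_\loc(B)$ and $\|Du\|_{6nq,\frac12B}\lesssim\|Du\|_{2,B}$.
\item If $u$ is harmonic, then there is a matrix $F$ with $|F|\lesssim\|Du\|_{2,B}$ and
\[
 \|Du-F\|_{2,\theta B}\lesssim(\theta+\theta^{-n}\eps^{1/4})\|Du\|_{2,B},\qquad\theta\in(0,\tfrac14].
\]
\end{enumerate}
\end{proposition}

\begin{proof}
If (a) fails, then after scaling there are structures $\sigma_k$ for which the unit ball $B$ is $\frac1k$-flat, while $\inf_E\|\dist(e_kE^{-1},G)\|_{q,B}$ stays away from zero. A subsequence of the metrics converges almost everywhere to a constant metric. Let $\sigma=e^*\sigma_0$ be the limit given by Lemma~\ref{lem:compact}. Each member $\phi$ of $\sigma$ is closed and, by Assumption~A(2), coclosed for the constant metric. Its coefficients are thus harmonic. Its length is constant, so $0=\Delta|\phi|^2=2|\nabla\phi|^2$. Hence $\sigma$ is constant and we may take for $e$ a constant $E\in K_\Lambda$. By dominated convergence $\|\dist(e_kE^{-1},G)\|_{q,B}\to0$, a contradiction.

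For (b) we use the rigidity estimate of~\cite[Thm.~3.1]{FJM1}. It states that for $v\in W^{1,2}(U;\R^n)$ on a bounded Lipschitz domain $U$ there is $R\in\SO(n)$ with
\[
 \|Dv-R\|_{L^2(U)}\le C\|\dist(Dv,\SO(n))\|_{L^2(U)}.
\]
The constant is invariant under dilations and uniform over uniformly bi-Lipschitz equivalent domains~\cite[Thm.~6]{FJM2}. Put $H=(g_B)^{1/2}\in K_\Lambda$. Since $e\in\SO(n)g^{1/2}$, we have $\dist(Du,\SO(n)H)\lesssim w_u+|g-g_B|$. Also $\|g-g_B\|_{2,B}\lesssim\eps^{1/2}$, as $g$ is bounded. Apply the rigidity estimate to $v=u\circ H^{-1}$ on the ellipsoid $HB$ and set $E=RH$.

The matrix $a$ is a Lipschitz function of $g$, so it is uniformly elliptic with $[a]_B\lesssim\eps$. Part (c) is therefore the interior Calder\'on--Zygmund estimate for divergence form equations~\cite{CP,BW}: for each finite $s$, solutions to $\Div(a\nabla v)=0$ in $B$ obey $\|\nabla v\|_{s,\frac12B}\le C\|\nabla v\|_{2,B}$, provided $[a]_B$ is small in terms of $n$, $s$ and the ellipticity bounds.

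For (d), let $\bar a$ be the mean of $a$ on $\frac12B$. The operator $v\mapsto(\operatorname{curl}v,\Div(v\bar a))$ on matrix fields has uniformly injective symbol, and it sends $Du$ to $\big(0,\Div(Du\,(\bar a-a))\big)$. By (c),
\[
 \|Du\,(\bar a-a)\|_{2,\frac12B}\le\|Du\|_{4,\frac12B}\|\bar a-a\|_{4,\frac12B}\lesssim\eps^{1/4}\|Du\|_{2,B}.
\]
Lemma~\ref{lem:linear}(b) on $\frac12B$ finishes the proof.
\end{proof}

\section{Boundedness of the defect}\label{sec:defect}

This section contains the central estimate. We always assume that $\eps$ is small enough for Proposition~\ref{prop:apriori}, and we write $w=w_u$ when $u$ is clear.

\begin{proposition}[Mean value inequality for the defect]\label{prop:sup}
There are $\eps,\delta_0>0$ such that, if $B$ is $\eps$-flat, $u$ is harmonic on $B$ and $\|w_u\|_{q,B}+\tau(B)\le\delta_0$, then
\[
 \|w_u\|_{L^\infty(\frac12B)}\lesssim\|w_u\|_{q,B}+\tau(B).
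\]
\end{proposition}

Its proof, in Section~\ref{subsec:iteration}, rests on the three lemmas below.

\subsection{Linearization}

\begin{lemma}[Freezing the coframe]\label{lem:freeze}
Let $(p,s)$ be either $(\frac32,2)$ or $(q,2q)$, and put $\kappa=1/(12q)$. Let $B$ be $\eps$-flat, let $u$ be harmonic on $B$ with $\|w\|_{2,B}\le\delta\le1$, and let $A$ be as in~\eqref{eq:adapted}. There is a constant matrix $A_0$ with $|A_0|\lesssim\|w\|_{s,\frac12B}+\tau(B)$ and
\[
 \|A-A_0\|_{p,\theta B}\lesssim\big(\theta+\theta^{-n}(\delta+\eps)^\kappa\big)\|w\|_{s,\frac12B}+\theta^{-n}\tau(B),\qquad\theta\in(0,\tfrac14].
\]
\end{lemma}

\begin{proof}
Use the coframe adapted to $u$. Proposition~\ref{prop:apriori}(b) and (c) provide $E\in K_\Lambda$ with
\begin{equation}\label{eq:Du}
 \|Du-E\|_{2,B}\lesssim\delta+\eps^{1/2},\qquad\|Du\|_{6nq,\frac12B}\lesssim1 .
\end{equation}

\textbf{Step 1}: the equation for $A$. Since $u\in W^{1,n}(\frac12B)$, approximation by smooth maps gives $d((Du)^*\sigma_0)=0$ and $\Div(\cof Du)=0$ on $\frac12B$. By~\eqref{eq:adapted},
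\[
 (Du)^*\sigma_0=e^*(I+A)^*\sigma_0,\qquad Du\,a=(I+A)\cof e,\qquad\cof Du=\cof(I+A)\cof e .
\]
Combining these facts with $d\sigma=T$ and $\Div(Du\,a)=0$, we find
\begin{equation}\label{eq:system}
\begin{aligned}
 d\Big(e^*\big((I+A)^*\sigma_0-\sigma_0\big)\Big)&=-T,\\
 \Div\Big(\big(I+A-\cof(I+A)\big)\cof e\Big)&=0 .
\end{aligned}
\end{equation}
The inner brackets are polynomials in $A$ of degree at most $n$, without constant term. Their linear parts are $A\cdot\sigma_0$ and $S(A)$. Keep these linear parts and replace $e$ by $E$ in them. Then~\eqref{eq:system} becomes
\begin{equation}\label{eq:frozen}
 P_EA=\sum_i\partial_if^i-(T,0),\qquad|f|\lesssim w\,m,\qquad m=|e-E|+w+w^{n-1}.
\end{equation}

\textbf{Step 2}: the error term. From $|e-E|\lesssim w+|Du-E|$ we get
\[
 m\lesssim(w+|Du-E|)(1+|Du|)^{n-2}\lesssim(1+|Du|)^n .
\]
By~\eqref{eq:Du} and the Cauchy--Schwarz inequality, $\|m\|_{1,\frac12B}\lesssim(\delta+\eps)^{1/2}$ and $\|m\|_{6q,\frac12B}\lesssim1$. Interpolation yields $\|m\|_{3q,\frac12B}\lesssim(\delta+\eps)^\kappa$. As $q>2$, both pairs of exponents satisfy $\frac1p-\frac1s\ge\frac1{3q}$, and therefore
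\[
 \|f\|_{p,\frac12B}\lesssim(\delta+\eps)^\kappa\|w\|_{s,\frac12B}.
\]
Since $p\le q$, the term $T$ is controlled by $\tau(B)$. Thanks to Proposition~\ref{prop:elliptic}, we can apply Lemma~\ref{lem:linear}(b) to~\eqref{eq:frozen} on $\frac12B$, and this is the claim.
\end{proof}

\subsection{Reverse H\"older inequality}

Lemma~\ref{lem:freeze} cannot be iterated as it stands, because $s>p$. To recover the loss we estimate the oscillation of $w$ on every small ball, including those on which $w$ is large.

\begin{lemma}[Oscillation of the defect]\label{lem:osc}
For every $\eta\in(0,1)$ there are $\eps_\eta>0$, $N\ge4$ and $C_\eta$ such that, if $NB$ is $\eps_\eta$-flat and $u$ is harmonic on $NB$, then
\[
 \inf_{c\in\R}\fint_B|w-c|\le\eta\sup_{1\le\lambda\le N}\|w\|_{2,\lambda B}+C_\eta\,\tau(NB).
\]
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:freeze} with $(p,s)=(\frac32,2)$ on a ball $N_1B$ with $\theta=1/N_1$. By choosing first $N_1\ge4$ large and then $\delta\in(0,1)$ small, both in terms of $\eta$, we arrange that
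\begin{equation}\label{eq:small_case}
 \|A-A_0\|_{\frac32,B}\le\eta\|w\|_{2,\frac12N_1B}+C_\eta\,\tau(N_1B)
\end{equation}
whenever $N_1B$ is $\eps$-flat with $\eps\le\delta$ and $\|w\|_{2,N_1B}\le\delta$. Let $N\ge N_1$ and $\eps\le\delta$, suppose that $NB$ is $\eps$-flat, and denote the supremum in the statement by $Y$.

If $Y\le\delta$, then~\eqref{eq:small_case} and~\eqref{eq:tau} give the claim with $c=|A_0|$.

If $Y>\delta$, then $\|Du\|_{2,NB}\lesssim1+Y\lesssim Y/\delta$. Take $F$ from Proposition~\ref{prop:apriori}(d) on $NB$, to be used with $\theta=1/N$, and take $E$ from Proposition~\ref{prop:apriori}(a) on $B$. With $c=\dist(FE^{-1},G)$, inequality~\eqref{eq:compare} gives
\[
 \fint_B|w-c|\lesssim\big(N^{-1}+N^n\eps^{1/4}+\mu(\eps)\big)\frac Y\delta .
\]
Since $\delta$ does not depend on $N$, we obtain the bound $\eta Y$ by taking $N$ large and then $\eps=\eps_\eta$ small.
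\end{proof}

\begin{lemma}[Gain of integrability]\label{lem:RH}
If $\eps$ is small, $B$ is $\eps$-flat and $u$ is harmonic on $B$, then
\[
 \|w\|_{2q,\frac12B}\lesssim\|w\|_{q,B}+\tau(B).
\]
\end{lemma}

\begin{proof}
Let $B$ be the unit ball and let $X$ be the right-hand side. Choose a $4$-Lipschitz function $\zeta\colon\R^n\to[0,1]$ that equals $1$ on $\frac12B$ and vanishes outside $\frac34B$. By Proposition~\ref{prop:apriori}(c), $f=\zeta w$ belongs to $L^{2q}(\R^n)$. Put
\[
 f^\sharp(x)=\sup_{B'\ni x}\inf_{c\in\R}\fint_{B'}|f-c|,\qquad\mathcal M_2f(x)=\sup_{B'\ni x}\|f\|_{2,B'} .
\]
Let $\eta\in(0,1)$ and $\eps\le\eps_\eta$, and take $N$ from Lemma~\ref{lem:osc}. We claim that
\begin{equation}\label{eq:sharp}
 f^\sharp(x)\le\eta\,\mathcal M_2f(x)+C'_\eta X(1+|x|)^{-n},\qquad x\in\R^n .
\end{equation}
Only balls $B'\ni x$ that meet $\frac34B$ matter. Let $\rho$ be the radius of such a ball. If $\rho>1/(16N)$, then $\fint_{B'}|f|\le\rho^{-n}X$ and $1+|x|\le(32N+2)\rho$, which is enough.

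If $\rho\le1/(16N)$, then $NB'\subseteq B$ and $|\zeta-\zeta(x)|\le8N\rho$ on $NB'$. Because $q>n$, we have
\[
 \rho\|w\|_{2,\lambda B'}\le\rho^\beta\|w\|_{q,B}\le X\quad(1\le\lambda\le N),\qquad\tau(NB')\le X .
\]
Exchanging $\zeta$ and $\zeta(x)$ in an average thus costs at most $8NX$. Lemma~\ref{lem:osc} yields
\begin{align*}
 \inf_c\fint_{B'}|f-c|&\le\zeta(x)\inf_c\fint_{B'}|w-c|+8NX\\
 &\le\eta\sup_{1\le\lambda\le N}\|\zeta(x)w\|_{2,\lambda B'}+(C_\eta+8N)X\\
 &\le\eta\,\mathcal M_2f(x)+(C_\eta+16N)X .
\end{align*}
Here $|x|\le1$, so~\eqref{eq:sharp} is proved.

For $f\in L^{2q}(\R^n)$, the Fefferman--Stein inequality~\cite[Thm.~5]{FS} gives $\|f\|_{L^{2q}}\le C\|f^\sharp\|_{L^{2q}}$, and the maximal theorem gives $\|\mathcal M_2f\|_{L^{2q}}\le C\|f\|_{L^{2q}}$, with $C=C(n,q)$. Hence
\[
 \|f\|_{L^{2q}}\le C^2\eta\|f\|_{L^{2q}}+C''_\eta X .
\]
Fix $\eta$ with $C^2\eta\le\frac12$ and absorb the first term.
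\end{proof}

\subsection{Iteration over scales}\label{subsec:iteration}

If $u$ is harmonic, so is $Lu$ for every constant matrix $L$. We use this freedom to remove $A_0$ at each scale.

\begin{proof}[Proof of Proposition~\ref{prop:sup}]
Write $X(u,B)=\|w_u\|_{q,B}+\tau(B)$.

\textbf{Step 1}: improvement at one scale. We claim that there are $\theta\in(0,\frac14]$ and $\delta,\eps,C_1>0$ with the following property. If $B$ is $\eps$-flat and $u$ is harmonic on $B$ with $X(u,B)\le\delta$, then some matrix $L$ satisfies
\begin{equation}\label{eq:step}
 |L-I|\le C_1X(u,B),\qquad\|w_{Lu}\|_{q,\theta B}\le\tfrac12\theta^\beta\|w_u\|_{q,B}+C_1\tau(B).
\end{equation}
Lemma~\ref{lem:freeze} with $(p,s)=(q,2q)$, followed by Lemma~\ref{lem:RH}, gives $|A_0|\lesssim X(u,B)$ and
\[
 \|A-A_0\|_{q,\theta B}\lesssim\big(\theta+\theta^{-n}(\delta+\eps)^\kappa\big)X(u,B)+\theta^{-n}\tau(B).
\]
For small $\delta$ we have $|A_0|\le\frac12$, and we put $L=(I+A_0)^{-1}$. In the coframe adapted to $u$,
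\[
 D(Lu)\,e^{-1}=L(I+A)=I+L(A-A_0),
\]
so $w_{Lu}\le2|A-A_0|$. Since $\beta<1$, we obtain~\eqref{eq:step} by choosing first $\theta$ and then $\delta$ and $\eps$ small.

\textbf{Step 2}: summing the corrections. Let $r$ be the radius of $B$ and put $X=X(u,B)\le\delta_0$. Fix $x\in\frac12B$, and let $B_k\subseteq B$ be the ball with center $x$ and radius $\theta^kr/2$. Starting from $u_0=u$, we construct $u_{k+1}=L_ku_k$ by applying Step~1 to $u_k$ on $B_k$. By induction,~\eqref{eq:step} and~\eqref{eq:tau} give
\begin{equation}\label{eq:decay}
 \|w_{u_k}\|_{q,B_k}\le\theta^{k\beta}\big(\|w_u\|_{q,B_0}+2C_1\theta^{-\beta}\tau(B_0)\big).
\end{equation}
In particular $X(u_k,B_k)\lesssim\theta^{k\beta}X$. For small $\delta_0$ this keeps $X(u_k,B_k)$ below $\delta$, so the construction continues for all $k$.

It follows that $\sum_k|L_k-I|\lesssim X$. After decreasing $\delta_0$, the products $\bar L_k=L_{k-1}\cdots L_0$ are invertible with $|\bar L_k^{-1}-I|\lesssim X$, uniformly in $k$ and $x$. From $u=\bar L_k^{-1}u_k$ we get $w_u\lesssim w_{u_k}+X$. By~\eqref{eq:decay}, $\|w_u\|_{q,B_k}\lesssim X$ for all $k$. Letting $k\to\infty$ shows that $w_u(x)\lesssim X$ at every Lebesgue point $x\in\frac12B$ of $w_u$.
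\end{proof}

\section{The special holonomy equations}\label{sec:nonlinear}

We now turn the bound for the defect into a chart, and then prove the results of the introduction.

\subsection{Bi-Lipschitz harmonic charts}

\begin{proposition}[Existence of charts]\label{prop:chart}
For every $\delta>0$ there is $\eps>0$ such that each $\eps$-flat ball $B$ carries a harmonic map $u$ with $w_u\le\delta$ almost everywhere on $\frac14B$ and
\begin{equation}\label{eq:bilip}
 (2\Lambda)^{-1}|x-y|\le|u(x)-u(y)|\le2\Lambda|x-y|,\qquad x,y\in\tfrac18B .
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $\delta$ is small. Take $E$ from Proposition~\ref{prop:apriori}(a), and let $u$ be the harmonic map with $u-Ex\in W^{1,2}_0(B)$. Then $\Div((Du-E)a)=\Div(E(a_B-a))$, and the energy estimate gives $\|Du-E\|_{2,B}\lesssim\eps^{1/2}$. By interpolation with Proposition~\ref{prop:apriori}(c), $\|Du-E\|_{q,\frac12B}$ is bounded by a constant times a positive power of $\eps$. Inequality~\eqref{eq:compare} with $F=E$ shows that
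\[
 \|w_u\|_{q,\frac12B}\lesssim\|Du-E\|_{q,\frac12B}+\mu(\eps).
\]
For small $\eps$, Proposition~\ref{prop:sup} on $\frac12B$ therefore gives $w_u\le\delta$ on $\frac14B$. In particular $|Du|\lesssim1$ there.

Given distinct $x,y\in\frac18B$, let $B'\subseteq\frac14B$ be the ball with diameter $[x,y]$. Proposition~\ref{prop:apriori}(b) and the bound for $Du$ provide $E'\in K_\Lambda$ with $\|Du-E'\|_{q,B'}\lesssim(\delta+\eps^{1/2})^{2/q}$. By Morrey's inequality,
\[
 |u(x)-u(y)-E'(x-y)|\lesssim(\delta+\eps^{1/2})^{2/q}|x-y| .
\]
For small $\delta$ and $\eps$ this implies~\eqref{eq:bilip}.
\end{proof}

\subsection{Regularity in the chart and conclusion of Theorem~\ref{thm:local}}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $B$ be the unit ball, and take $u$ from Proposition~\ref{prop:chart} for a small $\delta$ to be fixed below. The sets $V=u(\frac1{16}B)$ and $V'=u(\frac18B)$ are open by invariance of domain. By~\eqref{eq:bilip}, $|V|\approx1$ and $\dist(V,\partial V')\gtrsim1$.

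\textbf{Step 1}: the equation in the chart. By~\eqref{eq:adapted}, the structure $\tilde\sigma=(u^{-1})^*\sigma$ on $V'$ has the coframe $(I+A)^{-1}\circ u^{-1}$, which is within $C\delta$ of $I$. Multiplying it on the left by the inverse of a nearest element of $G$, we obtain
\[
 \tilde\sigma=(I+Z)^*\sigma_0,\qquad Z\colon V'\to\fm\text{ measurable},\qquad|Z|\lesssim\delta .
\]
Bi-Lipschitz pull-back commutes with $d$ on forms that lie in $L^q$ together with their exterior derivative. Hence $d\tilde\sigma=\tilde T$, where $\tilde T=(u^{-1})^*T$ and $\|\tilde T\|_{L^q(V')}\lesssim1$. A change of variables in the weak form of $\Div(Du\,a)=0$ shows that $\Div\tilde a=0$ on $V'$, where
\[
 \tilde a=\det(I+Z)\,(I+Z)^{-1}(I+Z)^{-\top}=I-S(Z)+O(|Z|^2).
\]
The equations $(d\tilde\sigma,-\Div\tilde a)=(\tilde T,0)$ thus take the form
\begin{equation}\label{eq:conservation}
 \sum_i\partial_i\big(\Phi^i(Z)\big)=(\tilde T,0).
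\end{equation}
The maps $\Phi^i$ depend only on $\sigma_0$ and are analytic near $0\in\fm$. Comparison with~\eqref{eq:P} shows that $D\Phi^i(0)=P_I^i$.

\textbf{Step 2}: one derivative. Choose $\zeta\in C_c^\infty(V')$ with $\zeta=1$ on $V$ and $\|\zeta\|_{C^2}\lesssim1$. Let $D_h$ be a difference quotient with small step $h$ in a coordinate direction. By~\eqref{eq:conservation},
\[
 \sum_i\partial_i\big(\zeta D_h\Phi^i(Z)\big)=\zeta D_h(\tilde T,0)+\sum_i(\partial_i\zeta)\,D_h\Phi^i(Z).
\]
Moving $D_h$ onto the test function, we see that the right-hand side has norm $\lesssim1$ in $W^{-1,q}(\R^n)$, uniformly in $h$. The same is true of $\zeta D_hZ$. The mean value theorem gives $|D_h\Phi^i(Z)-P^i_ID_hZ|\lesssim\delta|D_hZ|$. By Proposition~\ref{prop:elliptic} and Lemma~\ref{lem:linear}(a),
\[
 \|\zeta D_hZ\|_{L^q}\lesssim1+\delta\|\zeta D_hZ\|_{L^q}.
\]
The last norm is finite because $Z$ is bounded, so it can be absorbed for small $\delta$. Letting $h\to0$ gives $\|DZ\|_{L^q(V)}\lesssim1$, and with it the asserted bound for $\tilde\sigma$.

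\textbf{Step 3}: analyticity. Suppose that $T=e^*T_0$, so that $\tilde T=(I+Z)^*T_0$. Applying $\sum_j(P_I^j)^\top\partial_j$ to~\eqref{eq:conservation}, we obtain on $V$ the system
\[
 \sum_{i,j}\partial_j\Big((P^j_I)^\top D\Phi^i(Z)\,\partial_iZ\Big)=\sum_j\partial_j\Big((P^j_I)^\top\big((I+Z)^*T_0,0\big)\Big)
\]
for the $\fm$-valued map $Z$. By Proposition~\ref{prop:elliptic}, it satisfies the Legendre--Hadamard condition when $\delta$ is small. We now fix $\delta$, and hence $\eps$.

Step~2 and Morrey's inequality give $Z\in C^{0,\beta}_\loc(V)$. If $Z\in C^{k,\beta}_\loc$ for some $k\ge0$, then the coefficients of the system and the field under the divergence on the right are of this class. The Schauder estimates for systems in divergence form~\cite[Ch.~5]{GM} then give $Z\in C^{k+1,\beta}_\loc$. So $Z$ is smooth. Smooth solutions of analytic elliptic systems are analytic~\cite{Morrey}, which completes the proof.
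\end{proof}

\subsection{The analytic atlas and conclusion of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $q=2n$. Since $T=0$ and $g$ has vanishing mean oscillation, every point of $M$ is, in a smooth chart, the center of a ball to which Theorem~\ref{thm:local} applies. This covers $M$ by bi-Lipschitz harmonic charts in which $\sigma$, $g$ and the coframe $I+Z$ are analytic.

For two such charts $u$ and $u'$, the components of $u'\circ u^{-1}$ are Lipschitz weak solutions to the Laplace equation of an analytic metric, and so they are analytic. The charts therefore form an analytic atlas. We write $\tilde M$ for the resulting manifold. On $\tilde M$ the equation $d\sigma=0$ holds classically, and Assumption~A(3) gives $\nabla\sigma=0$.

Finally, let $M$ be closed and $g$ continuous. Given $\eta>0$, choose a smooth metric $g'$ on $M$ with $(1+\eta)^{-1}g\le g'\le(1+\eta)g$. The identity is then a $(1+\eta)$-bi-Lipschitz map between the smooth Riemannian manifolds $(M,g')$ and $(\tilde M,g)$. By Shikata's theorem~\cite{Shikata}, closed manifolds related by such a map are diffeomorphic once $\eta$ is below a constant depending only on $n$.
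\end{proof}

\subsection{Critical points, limits and singular sets}

\begin{proof}[Proof of Corollary~\ref{cor:applications}]
In each case we produce a bounded weak solution with continuous metric, to which Theorem~\ref{thm:main} applies.

In (a), the metric and the volume form are smooth pointwise functions of $\varphi$. The derivative of the volume at $t=0$ equals $\frac13\int_M d\chi\wedge*_g\varphi$. Its vanishing for all $\chi$ means that $d(*_g\varphi)=0$. Hence $(\varphi,*_g\varphi)$ solves~\eqref{eq:SH}.

In (b), the structures with large $k$ have a common constant $\Lambda$ on every relatively compact coordinate ball. Lemma~\ref{lem:compact} and a diagonal argument give a subsequence that converges almost everywhere on $M$ to a bounded weak solution with metric $g$.

In (c), $\sigma$ is a bounded $G$-structure on $M$, since $\Sigma$ is a null set and $g$ is continuous. Let $\chi$ be a smooth test form supported in a chart. The compact set $\Sigma\cap\operatorname{supp}\chi$ can be covered by finitely many balls whose radii $r_j$ make $\sum_jr_j^{n-1}$ arbitrarily small. This yields smooth cut-off functions $\zeta_k$, equal to $1$ near that set, with $\zeta_k\to0$ in $W^{1,1}$. Testing $d\sigma=0$ on $M\setminus\Sigma$ with $(1-\zeta_k)\chi$ and letting $k\to\infty$ shows that $d\sigma=0$ on $M$.
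\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} M.~Avellaneda and F.-H.~Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. \textbf{40} (1987).

\bibitem{Bryant} R.~L.~Bryant, \emph{Calibrated embeddings in the special Lagrangian and coassociative cases}, Ann. Global Anal. Geom. \textbf{18} (2000).

\bibitem{BW} S.-S.~Byun and L.~Wang, \emph{Elliptic equations with BMO coefficients in Reifenberg domains}, Comm. Pure Appl. Math. \textbf{57} (2004).

\bibitem{CP} L.~A.~Caffarelli and I.~Peral, \emph{On $W^{1,p}$ estimates for elliptic equations in divergence form}, Comm. Pure Appl. Math. \textbf{51} (1998).

\bibitem{CH} E.~Calabi and P.~Hartman, \emph{On the smoothness of isometries}, Duke Math. J. \textbf{37} (1970).

\bibitem{CN} J.~Cheeger and A.~Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. \textbf{182} (2015).

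\bibitem{DK} D.~M.~DeTurck and J.~L.~Kazdan, \emph{Some regularity theorems in Riemannian geometry}, Ann. Sci. \'Ecole Norm. Sup. \textbf{14} (1981).

\bibitem{FS} C.~Fefferman and E.~M.~Stein, \emph{$H^p$ spaces of several variables}, Acta Math. \textbf{129} (1972).

\bibitem{Fernandez} M.~Fern\'andez, \emph{A classification of Riemannian manifolds with structure group $\mathrm{Spin}(7)$}, Ann. Mat. Pura Appl. \textbf{143} (1986).

\bibitem{FG} M.~Fern\'andez and A.~Gray, \emph{Riemannian manifolds with structure group $G_2$}, Ann. Mat. Pura Appl. \textbf{132} (1982).

\bibitem{FH} L.~Foscolo and M.~Haskins, \emph{New $G_2$-holonomy cones and exotic nearly K\"ahler structures on $S^6$ and $S^3\times S^3$}, Ann. of Math. \textbf{185} (2017).

\bibitem{FJM1} G.~Friesecke, R.~D.~James and S.~M\"uller, \emph{A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity}, Comm. Pure Appl. Math. \textbf{55} (2002).

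\bibitem{FJM2} G.~Friesecke, R.~D.~James and S.~M\"uller, \emph{A hierarchy of plate models derived from nonlinear elasticity by Gamma-convergence}, Arch. Ration. Mech. Anal. \textbf{180} (2006).

\bibitem{GM} M.~Giaquinta and L.~Martinazzi, \emph{An introduction to the regularity theory for elliptic systems, harmonic maps and minimal graphs}, 2nd ed., Edizioni della Normale, 2012.

\bibitem{Hitchin} N.~Hitchin, \emph{Stable forms and special metrics}, Contemp. Math. \textbf{288} (2001).

\bibitem{Iwaniec} T.~Iwaniec, \emph{Projections onto gradient fields and $L^p$-estimates for degenerated elliptic operators}, Studia Math. \textbf{75} (1983).

\bibitem{JMV} T.~Jin, V.~Maz'ya and J.~Van~Schaftingen, \emph{Pathological solutions to elliptic problems in divergence form with continuous coefficients}, C. R. Math. Acad. Sci. Paris \textbf{347} (2009).

\bibitem{JLS} V.~Julin, T.~Liimatainen and M.~Salo, \emph{$p$-harmonic coordinates for H\"older metrics and applications}, arXiv:1507.03874.

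\bibitem{LL} C.~Li and Y.~Li, \emph{$C^0$ stability of torsion-free $G_2$ structures along the Laplacian flow}, arXiv:2611.26144.

\bibitem{LW} J.~D.~Lotay and Y.~Wei, \emph{Stability of torsion-free $G_2$ structures along the Laplacian flow}, J. Differential Geom. \textbf{111} (2019).

\bibitem{MR} D.~Martino and T.~Rivi\`ere, \emph{Construction of harmonic coordinates for weak immersions}, arXiv:2510.10601.

\bibitem{Morrey} C.~B.~Morrey, \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations.~I}, Amer. J. Math. \textbf{80} (1958).

\bibitem{Moser} R.~Moser, \emph{Vanishing mean oscillation and regularity in the calculus of variations}, preprint, MPI MIS Leipzig, 2001.

\bibitem{Reshetnyak} Yu.~G.~Reshetnyak, \emph{Liouville's theorem on conformal mappings for minimal regularity assumptions}, Siberian Math. J. \textbf{8} (1967).

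\bibitem{RRT} J.~W.~Robbin, R.~C.~Rogers and B.~Temple, \emph{On weak continuity and the Hodge decomposition}, Trans. Amer. Math. Soc. \textbf{303} (1987).

\bibitem{Salamon} S.~Salamon, \emph{Riemannian geometry and holonomy groups}, Pitman Research Notes in Mathematics 201, Longman, 1989.

\bibitem{Shikata} Y.~Shikata, \emph{On a distance function on the set of differentiable structures}, Osaka J. Math. \textbf{3} (1966).

\bibitem{SY} B.~Street and L.~Yao, \emph{Improving the regularity of vector fields}, arXiv:2105.10120.

\bibitem{Swann} A.~Swann, \emph{HyperK\"ahler and quaternionic K\"ahler geometry}, Math. Ann. \textbf{289} (1991).

\bibitem{Taylor} M.~Taylor, \emph{Existence and regularity of isometries}, Trans. Amer. Math. Soc. \textbf{358} (2006).

\end{thebibliography}

\end{document}
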